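\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Hi}{\mathscr H}
\newcommand{\Al}{\mathfrak A}
\newcommand{\Rw}{\mathfrak R}
\newcommand{\Lw}{\mathfrak L}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\underline P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\out}{\mathrm{out}}
\newcommand{\Pol}{\mathcal P}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\supp}{\operatorname{supp}}

\title{Asymptotic Completeness in Wedge-Local Quantum Field Theory\\
and in the Weakly Coupled $\Pol(\varphi)_2$ Models}
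\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The weakly coupled $\Pol(\varphi)_2$ models are shown to be asymptotically complete, at all energies and without cutoffs. This is deduced from a completeness theorem for two-dimensional wedge-local theories. Its hypotheses are a mass gap, the split property for one pair of wedges, and the absence of a second phase. The last two are proved here for the models.
\end{abstract}

\section{Introduction}

A quantum field theory is asymptotically complete if each of its states looks at large times like a configuration of freely moving stable particles. Haag--Ruelle theory \cite{Ha58,Ru62} constructs such configurations, and Duell \cite{Du18} showed that wedge locality suffices for this, whatever the number of particles. Whether they exhaust the Hilbert space is the first problem raised at the end of \cite{Du18}.

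For the standard interacting models this problem has been open since their construction. In weakly coupled $\Pol(\varphi)_2$ theories completeness is known in the two- and three-particle regions \cite{SZ76,CD82}, and it is known at all energies if the interaction is cut off in space \cite{DG00}. Without cutoffs, completeness at all energies has been obtained for massive models with an explicit factorizing $S$-matrix \cite{Le08,DD21}. Haag and Swieca \cite{HS65} proposed that phase space properties should imply it in general, and Buchholz \cite{Bu95} pointed to the split property as a source of particle structure. The general results in this direction concern the convergence of particle detectors \cite{DyG14,Kr23}.

In this paper we prove that the weakly coupled $\Pol(\varphi)_2$ models are asymptotically complete (Theorem~\ref{thm:model}). The bound on the coupling does not depend on the energy, so collisions above arbitrarily many production thresholds are covered. In particular the $S$-matrix, whose non-triviality was shown in \cite{OS76,EEF76}, is unitary. The result follows from a theorem on wedge algebras (Theorem~\ref{thm:main}), which assumes neither fields nor Lorentz covariance nor the existence of particles.

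The mechanism is the following. A state of bounded energy looks like the vacuum near most points of the line, and the split property allows us to cut it there into pieces. Each piece has its own energy-momentum, and because of the mass gap $m$ only boundedly many are excited. On a large scale the state is thus a random configuration of points $x_i$ with energy-momenta $p_i$. The quantity
\begin{equation}\label{eq:q}
 q_{b,v}=\sum_{x_i>b}(p_i^1-vp_i^0)
\end{equation}
jumps upwards whenever a freely moving point crosses the line $b=vt$, in either direction. Collisions near the line can spoil this monotonicity. We therefore move the dividing point from $b$ to a maximizer of
\[
 b'\longmapsto \sum_i p_i^0\,(x_i-b')_+-\frac{(b'-b)^2}{2\kappa},\qquad 1\ll\kappa\ll t .
\]
Every point produces a kink of size at least $m$ in the first term, so a maximizer keeps a distance of order $m\kappa$ from all points. The modified quantity then depends on a small cluster only through its energy, its momentum and its boost generator $\sum x_ip_i^0$. These evolve freely whatever happens inside the cluster, and modular theory provides the boost generator in any wedge-local theory. We obtain observables which increase in time up to summable errors. They show that a gap of size proportional to $t$ eventually stays open. A second estimate shows that such a gap does open in states of continuous mass, and completeness follows by induction on the energy.

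Several ideas come from non-relativistic $N$-body scattering \cite{SS87,Gr90,De93}. The maximization is a relativistic version of Graf's convex function \cite{Gr90}. The second estimate plays the role of the Mourre estimate and shares the inductive structure of \cite{FH82}, and the inverse wave operators are of Deift--Simon type \cite{DS77}. For the models we adapt Fr\"ohlich's soliton automorphisms \cite{Fro76}, the number estimates of Glimm and Jaffe \cite{GJ70b}, and an argument of Lebowitz and Martin-L\"of \cite{LM72}.

Section~\ref{sec:frame} gives the assumptions and results. States are cut in Section~\ref{sec:cut}, and the monotone observables are built in Section~\ref{sec:mono}. Section~\ref{sec:press} contains the Mourre-type estimate and Section~\ref{sec:wave} the proof of Theorem~\ref{thm:main}. Section~\ref{sec:model}, on the models, can be read directly after Section~\ref{sec:frame}.

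\section{Wedge-Local Theories in Two Dimensions}\label{sec:frame}

We are given a separable Hilbert space $\Hi$ with $\dim\Hi>1$, a continuous unitary representation $U(t,x)=\e^{\ii(tH-xP)}$ of $\R^2$, an invariant unit vector $\Omega$, and a von Neumann algebra $\mathfrak M$ assigned to the wedge $\{|t|<x\}$. We write $\alpha=\operatorname{Ad}U$, $U(t)=U(t,0)$, $\omega=\langle\Omega,\cdot\,\Omega\rangle$, $\PP=(H,P)$ and $M=\sqrt{H^2-P^2}$. The spectral subspaces for $\PP\in\Delta$ and for $H\le E$ are $\Hi(\Delta)$ and $\Hi_E$, and $1_E$ projects onto the latter.

Put $\Rw(a)=\alpha_{(0,a)}(\mathfrak M)$ and $\Lw(a)=\Rw(a)'$. To closed intervals of the time-zero line we assign
\[
 \Al([a,\infty))=\Rw(a),\qquad \Al((-\infty,b])=\Lw(b),\qquad \Al([a,b])=\Rw(a)\cap\Lw(b).
\]
For a finite union $X$ of such intervals, $\Al(X)$ is generated by the algebras of the components. Operators in $\Al(X)$ with $X$ bounded are called local. We write $X^r$ for the closed $r$-neighbourhood of $X$ and $X^c$ for the closure of its complement. The assumptions are these.
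\begin{itemize}
\item[(W1)] {\bf Wedge locality.} $\alpha_{(t,x)}(\mathfrak M)\subset\mathfrak M$ for $|t|\le x$, and $\Omega$ is cyclic and separating for $\mathfrak M$.
\item[(W2)] {\bf Mass gap.} For some $m>0$ the spectrum of $\PP$ on $\Omega^\perp$ is contained in $\Sigma_m=\{p: p^0\ge\sqrt{m^2+(p^1)^2}\}$.
\item[(W3)] {\bf Split property.} For some $\ell_*>0$ the map $AA'\mapsto A\otimes A'$ extends to an isomorphism $\Lw(0)\vee\Rw(\ell_*)\to\Lw(0)\bar\otimes\Rw(\ell_*)$.
\item[(W4)] {\bf Single phase.} For every $E$ and every local $A$,
\[
 \lim_{L\to\infty}\Big\|1_E\Big(\frac1L\int_0^L\alpha_{(0,x)}(A)\dd x-\omega(A)\Big)1_E\Big\|=0 .
\]
\end{itemize}
Assumption (W1) describes a translation covariant net with wedge duality, as in \cite{Du18}, and gives $\alpha_t\Al(X)\subset\Al(X^{|t|})$. Assumption (W3) follows from modular nuclearity \cite{BL04}. Assumption (W4) excludes long stretches of another vacuum between two solitons. It cannot be dropped: the even part of a free massive field satisfies (W1)--(W3) and has no one-particle states.

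Let $\Hi_{\rm p}$ be the closed span of all eigenvectors of $M$ with positive eigenvalue, isolated or not. It describes all stable particles, including bound states. The velocity support of a vector in $\Hi_{\rm p}$ is its spectral support for $P/H$.

\begin{Def}
For a closed interval $J$, let $\Hi^+(J)$ consist of the vectors $\Psi$ such that for every $\eps>0$ there is a norm-bounded family $A(t)\in\alpha_t\Al(tJ^\eps)$ with $A(t)\Omega\to\Psi$ as $t\to\infty$.
\end{Def}

\begin{Thm}\label{thm:main}
Assume {\rm(W1)--(W4)}.
\begin{enumerate}[(i)]
\item Let $\Psi_1,\dots,\Psi_n\in\Hi_{\rm p}$ have velocity supports in disjoint compact intervals $J_1>\dots>J_n$. Then $\Psi_k\in\Hi^+(J_k)$. For corresponding families $A_k(t)$ with disjoint $J_k^\eps$ the limit
\[
 \Psi_1\times\dots\times\Psi_n=\lim_{t\to\infty}A_1(t)\cdots A_n(t)\Omega
\]
exists and depends only on the $\Psi_k$. The scalar product of two such vectors is $\delta_{nn'}\prod_k\langle\Psi_k,\Psi_k'\rangle$.
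\item The closed span $\Hi^\out$ of these vectors and $\Omega$ is all of $\Hi$.
\end{enumerate}
The same holds for $t\to-\infty$. Hence both wave operators are unitary maps from the Fock space over $\Hi_{\rm p}$ onto $\Hi$, and the $S$-matrix is unitary.
\end{Thm}

For isolated mass shells these are the usual scattering states (Remark~\ref{rem:hr}).

\begin{Thm}\label{thm:model}
Let $\Pol$ be a real polynomial bounded from below. There is $g_1>0$ such that for $0\le g\le g_1$ the infinite-volume $g\Pol(\varphi)_2$ model with bare mass one satisfies {\rm(W1)--(W4)}. It is therefore asymptotically complete.
\end{Thm}

We use three general facts.
\begin{itemize}
\item[(T1)] If $[\alpha_t(A),A']=0$ for $|t|\le\ell$, then $|\omega(AA')-\omega(A)\omega(A')|\le\e^{-m\ell}\|A\|\|A'\|$ \cite{Fre85}.
\item[(T2)] If the functionals induced by two vectors $\Phi,\Psi$ on a von Neumann algebra $\mathfrak N$ have norm distance $d$, then $\inf\|\Phi-V\Psi\|^2\le d$, the infimum being over unitaries $V\in\mathfrak N'$ \cite{Bur69,Al83}. By weak compactness some contraction in $\mathfrak N'$ achieves this bound.
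\item[(T3)] $\mathfrak M$ is a type III factor \cite{Lo79}. If $\e^{-2\pi K}$ is its modular operator, then $\e^{\ii\theta K}$ acts on translations and wedge algebras as the boost of rapidity $\theta$ \cite{Bo92}. In particular $\alpha_t(K)=K+tP$, and the modular operator of $\Rw(a)$ is $\e^{-2\pi K_a}$ with $K_a=K-aH$.
\end{itemize}
Linear combinations of $H,P,K$ always denote generators of one-parameter subgroups of the Poincar\'e group. Constants $C$ may depend on energy bounds, but not on the state or on the large parameter.

\section{Cutting States of Bounded Energy}\label{sec:cut}

\subsection{Factorization and Localization}

A \emph{region} is a finite union $X$ of closed intervals such that all components of $X$ and $X^c$ have length at least $\ell_*$. Lengths denoted by $\ell$ are at least $\ell_*$. Part (i) of the next lemma is of a known type \cite{Mu98}. Part (ii) shows that the mass gap makes the split property quantitative.

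\begin{Lem}\label{lem:split}
Let $X$ be a region whose components $X_0,\dots,X_n$ have mutual distance at least $\ell$.
\begin{enumerate}[(i)]
\item $\Al(X)\cong\bar\bigotimes_i\Al(X_i)$ and $\Al(X^c)'=\Al(X)$.
\item On $\Al(X)$ we have $\|\omega-\omega\otimes\dots\otimes\omega\|\le n\,\epsilon(\ell)$, where $\epsilon(\ell)=O(\ell^{-\infty})$.
\end{enumerate}
Moreover the local operators act irreducibly.
\end{Lem}

\begin{proof}
{\bf Ad (i).} The isomorphism in (W3) is spatial, because the algebras are of type III. So for $b-a\ge\ell_*$ there is a type I factor between $\Rw(b)$ and $\Rw(a)$. Choosing one for each gap of $X$ gives the first claim. Choosing one for each bounded component of $X$ writes $\Hi$ as a tensor product with one factor for each component $G$ of $X^c$. The algebra $\Al(G)$ acts in its own factor. Its commutant there is generated by the parts of $\Lw(\inf G)$ and $\Rw(\sup G)$ acting in that factor, and these lie in $\Al(X)$. Thus $\Al(X^c)'\subset\Al(X)$. The converse is locality.

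{\bf Ad (ii).} Let $\epsilon(\ell)$ be the norm of $\omega-\omega\otimes\omega$ on $\Lw(0)\vee\Rw(\ell)$. The stated bound follows by induction on $n$. By (T1) and (W1) we have $\bigcap_a\Rw(a)=\bigcap_a\Lw(a)=\mathbb C$. Hence the algebras $\Lw(-\ell)\bar\otimes\Rw(\ell)$ decrease to $\mathbb C$. This gives irreducibility, and also $\epsilon(\ell)\to0$ by weak compactness of the unit ball.

By (T2) the product state on $\Lw(0)\vee\Rw(\ell)$ is induced by a vector $\Omega'$ with $\|\Omega-\Omega'\|^2\le2\epsilon(\ell)$. As $\Omega'$ induces $\omega$ on $\Rw(\ell)$, it equals $V_0\Omega$ for an isometry $V_0\in\Lw(\ell)$. By (T1), the vector $(1-V_0)\Omega$ induces $\|\Omega-\Omega'\|^2\omega$ on $\Rw(2\ell)$ up to $4\e^{-m\ell}$. So (T2) gives $V_1\in\Lw(2\ell)$ with
\[
 \|V_1\|^2\le2\epsilon(\ell),\qquad \|\Omega-\Omega'-V_1\Omega\|\le2\e^{-m\ell/2}.
\]
Take a contraction $Z\in\Lw(0)\vee\Rw(3\ell)$ and put $Z'=Z-(\mathrm{id}\otimes\omega)(Z)$. Then
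\[
 (\omega-\omega\otimes\omega)(Z)=\langle\Omega,Z'\Omega\rangle-\langle\Omega',Z'\Omega'\rangle
 =\omega(V_1^*Z'+V_0^*Z'V_1)+O(\e^{-m\ell/2}).
\]
The last argument lies in $\Lw(2\ell)\vee\Rw(3\ell)$ and is annihilated by $\mathrm{id}\otimes\omega$. Therefore
\[
 \epsilon(3\ell)\le C\epsilon(\ell)^{3/2}+C\e^{-m\ell/2}.
\]
Since $\epsilon$ decreases to zero, it decays faster than every power.
\end{proof}

The deviation of a vector from the vacuum in $X$ is measured by
\[
 d_\Psi(X)=\big\|\big(\langle\Psi,\cdot\,\Psi\rangle-\|\Psi\|^2\omega\big)|_{\Al(X)}\big\| .
\]

\begin{Lem}\label{lem:loc}
Let $\|\Psi\|\le1$ and let $X$ be a region.
\begin{enumerate}[(i)]
\item There is $V\in\Al(X)$ with $\|V\|\le\|\Psi\|$ and $\|\Psi-V\Omega\|^2\le d_\Psi(X^c)$. Conversely, $d_{V\Omega}((X^\ell)^c)\le\e^{-m\ell}\|V\|^2$ for all $V\in\Al(X)$.
\item If the components $G_i$ of $X$ have disjoint neighbourhoods $G_i^\ell$, then
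\[
 d_\Psi(X)\le C\sum_i\big(d_\Psi(G_i^\ell)^{1/2}+\epsilon(\ell)\big).
\]
\item Let $I$ be an interval, $(e_j)$ an orthonormal basis of a Hilbert space $\mathscr K$, and $V\in\Al(I)\bar\otimes\mathrm B(\mathscr K)$. If $V(\Omega\otimes e_0)=\sum_j\Psi_j\otimes e_j$, then $\sum_jd_{\Psi_j}((I^\ell)^c)\le C\epsilon(\ell)\|V\|^2$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (i) follows from (T1), (T2) and Lemma~\ref{lem:split}(i). For (ii) let $\|\Psi\|=1$ and approximate $\Psi$ by $V\Omega$ with a unitary $V\in\Al(G_1^\ell)'$. On $\Al(G_1)\vee\Al(G_1^\ell)'$ the vacuum is a product state up to $3\epsilon(\ell)$. Hence so is the state of $V\Omega$, with first factor $\omega$. Thus $G_1$ splits off, and (ii) follows by induction and Lemma~\ref{lem:split}(ii). In (iii) we have $\Psi_j=V_j\Omega$ with $V_j\in\Al(I)$ and $\sum V_j^*V_j\le\|V\|^2$. Apply Lemma~\ref{lem:split}(ii) to $\sum_jV_j^*A_jV_j$, with arbitrary contractions $A_j\in\Al((I^\ell)^c)$.
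\end{proof}

We say that $\Psi$ is \emph{localized in $X$ up to $\eps$} if $\|\Psi-V\Omega\|\le\eps$ for some $V\in\Al(X)$ with $\|V\|\le C$. For bounded $\|\Psi\|$, a bound on $\|V\|$ by a power of $\ell$ is as good, by (i), if we enlarge $X$ by $\ell$ and $\eps$ by $O(\ell^{-\infty})$. If $V\in\Al(X)$ and $f$ is a Schwartz function of $H$ or of $\PP$, Fourier inversion shows that $f\,V\Omega$ is localized in $X^\ell$ up to $O(\ell^{-\infty})$. This remains true if the seminorms of $f$ grow like powers of $\log\ell$.

Let $B$ be a set of $n$ points at mutual distance at least $10\ell$. The $n+1$ components of $(B^\ell)^c$ are called blocks. The algebra $\Al((B^\ell)^c)$ acts on $\Hi$, and also on $\Hi^{\otimes(n+1)}$ with one block in each factor. We use the same letter for an operator in both representations. The algebra is of type III, so the two are unitarily equivalent. By (T2) there is a unitary intertwiner
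\[
 Y_B:\Hi\to\Hi^{\otimes(n+1)},\qquad \|Y_B\Omega-\Omega^\otimes\|^2\le2n\,\epsilon(\ell),
\]
where $\Omega^\otimes=\Omega\otimes\dots\otimes\Omega$. We call it the \emph{cut of width $\ell$ at $B$}. Below $n$ is at most a power of $\ell$.

Let $V\in\Al(X)$ with $X\subset(B^\ell)^c$ and $\|V\|\le C$. Let $g=(g_0,\dots,g_n)$ be Poincar\'e transformations such that $\alpha_{g_i}$ maps the algebra of the part of $X$ in block $i$ into the algebra of that block. Then $\alpha_g(V)$ is defined block by block, and with $U(g)=\bigotimes_iU(g_i)$
\begin{equation}\label{eq:inter}
 Y_B\,\alpha_g(V)\Omega=U(g)V\Omega^\otimes+O(\ell^{-\infty}).
\end{equation}
Let $\PP^\otimes$ be the total energy-momentum on the tensor product. If $X\subset(B^{3\ell/2})^c$, Fourier inversion gives for $f$ as above
\begin{equation}\label{eq:interf}
 Y_Bf(\PP)V\Omega=f(\PP^\otimes)V\Omega^\otimes+O(\ell^{-\infty}).
\end{equation}
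Finally let $\omega_i$ be the contraction which applies $\omega$ to the $i$-th tensor factor of an operator. Then
\begin{equation}\label{eq:VL}
 V=\sum_{\Lambda\subset\{0,\dots,n\}}V_\Lambda,\qquad V_\Lambda=\prod_{i\in\Lambda}(1-\omega_i)\prod_{i\notin\Lambda}\omega_i\,(V).
\end{equation}
The operator $V_\Lambda$ lives on the blocks in $\Lambda$. The vector $V_\Lambda\Omega^\otimes$ is the component of $V\Omega^\otimes$ in which exactly these factors are orthogonal to $\Omega$, so its energy is at least $m|\Lambda|$.

\subsection{Most Intervals are Empty}

\begin{Prop}\label{prop:empty}
For every $E$ there is $r\ge1$ such that for all unit vectors $\Psi\in\Hi_E$ and all bounded intervals $I$
\[
 \frac1{|I|}\int_Id_\Psi([b-\ell,b+\ell])\dd b\le C(\ell/|I|)^{1/r}+O(\ell^{-\infty}).
\]
\end{Prop}

\begin{proof}
\emph{Step 1: for fixed $\ell$ the left side tends to zero as $|I|\to\infty$, uniformly in $\Psi$.} Take unit vectors $\Psi_n\in\Hi_E$, lengths $L_n\to\infty$ and measurable sets $Z_n\subset[0,L_n]$. By (W4), each weak limit point of $L_n^{-1}\int_{Z_n}\langle\Psi_n,\alpha_{(0,x)}(\cdot)\Psi_n\rangle\dd x$ on the local operators is dominated by $\omega$. Since $\omega$ is pure there, the limit is a multiple of $\omega$. Choosing $Z_n$ according to the sign of the deviation, we get for local self-adjoint $A$
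\[
 \frac1{L_n}\int_0^{L_n}|\langle\Psi_n,\alpha_{(0,x)}(A)\Psi_n\rangle-\omega(A)|\dd x\to0 .
\]
By the proof of Lemma~\ref{lem:split}(i), $\Al([-\ell,\ell])$ lies in a type I factor $\mathfrak N$ of local operators. Choose a finite projection $e\in\mathfrak N$ with $\omega(e)$ close to $1$. Applying the last formula to a basis of the finite-dimensional algebra $e\mathfrak Ne$ proves the claim.

\emph{Step 2.} Fix an even $N$ with $Nm>E+3$. We claim that if bounded intervals $G_1,\dots,G_N$ have disjoint $\ell$-neighbourhoods, then every unit vector in $\Hi_E$ has the form
\begin{equation}\label{eq:dec}
 \Psi=\sum_{j=1}^NV_j\Omega+O(\ell^{-\infty}),\qquad V_j\in\Al(G_j)',\quad\|V_j\|\le C .
\end{equation}
First let $\Psi\in\Hi_{E+2}$ be a unit vector and fix a large width $\ell_0$. For large $\ell$, Step 1 and Lemma~\ref{lem:loc} provide a set $B$ of $2N$ points and a contraction $V\in\Al((B^{2\ell_0})^c)$ with $V\Omega$ as close to $\Psi$ as we wish. We can take one point on each side of each $G_j$, at a distance between $2\ell/3$ and $5\ell/6$. Let $\omega_{(j)}$ refer to the block containing $G_j$ and put $V_j=\omega_{(j)}\prod_{i<j}(1-\omega_{(i)})(V)$. Then $(V-\sum V_j)\Omega^\otimes$ is a component of $V\Omega^\otimes$ of energy at least $Nm$. By \eqref{eq:interf} it is small if $\ell_0$ is large. Thus
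\[
 \Big\|\Psi-\sum_jV_j\Omega\Big\|\le\tfrac12,\qquad V_j\in\Al(G_j^{\ell/2})',\quad\|V_j\|\le2^N .
\]
Now we iterate. Let $E^{(k)}=E+2-2/(k+1)$. Take smooth $0\le f_k\le1$, equal to $1$ on $[0,E^{(k)}]$ and supported in $[-1,E^{(k+1)}]$, with derivatives polynomially bounded in $k$. Starting with $\Psi_0=\Psi\in\Hi_E$, we find $V_{jk}\in\Al(G_j^{\ell/2})'$ of norm at most $2^{N-k}$ such that $\Psi_{k+1}=f_k(H)(\Psi_k-\sum_jV_{jk}\Omega)$ has norm at most $2^{-k-1}$. Then $\Psi=\sum_{j,k}f_k(H)V_{jk}\Omega$. Write $f_k(H)V_{jk}\Omega=\int\hat f_k(t)\alpha_t(V_{jk})\Omega\dd t$ and discard $|t|>\ell/2$. This gives \eqref{eq:dec}, because $\sum_k2^{-k}\int|t^n\hat f_k(t)|\dd t<\infty$ for every $n$.

\emph{Step 3.} Put $r=N^2$. Let $I_1,\dots,I_n$ be bounded intervals at mutual distance more than $4\ell$, and let $A_i\in\Al(I_i)$ be self-adjoint with $\omega(A_i)=0$ and $\|A_i\|\le2$. Consider the expectation in $\Psi$ of a product of $r$ different $A_i$. Divide the factors into $N$ consecutive groups of $N$. Expand the right vector by \eqref{eq:dec}, taking for $G_j$ the convex hull of the sets $I_i^\ell$ in group $j$. In the $j$-th term expand the left vector by \eqref{eq:dec}, using the $N$ sets $I_i^\ell$ of that group. Every resulting term is $\omega(A_iZ)$ with $Z\in\Al(I_i^\ell)'$, and is $O(\ell^{-\infty})$ by (T1). Hence
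\[
 \Big(\sum_i\langle\Psi,A_i\Psi\rangle\Big)^r\le\Big\langle\Psi,\Big(\sum_iA_i\Big)^r\Psi\Big\rangle\le Cn^{r-1}+n^rO(\ell^{-\infty}).
\]
So $n^{-1}\sum_id_\Psi(I_i)\le Cn^{-1/r}+O(\ell^{-\infty})$. Averaging over arithmetic progressions of step $7\ell$ finishes the proof.
\end{proof}

\section{Monotone Observables}\label{sec:mono}

\subsection{The Classical Description at Large Scales}

Fix $E$, and put $E_1=E+5$ and $N=\lceil(E_1+3)/m\rceil$. Let $h\in C_c^\infty((-1,E+4))$ satisfy $0\le h\le1$ and $h=1$ on $[0,E+3]$.

A \emph{configuration} $\xi$ is a finite family of points $(x_i,p_i)\in\R\times\Sigma_m$. Its total energy and momentum are $H(\xi)$ and $P(\xi)$, and we abbreviate $h(H(\xi))$ by $h$. If $H(\xi)\le E_1+3$, it has at most $N$ points. Its free evolution $\xi_t$ has the points $(x_i+tp_i^1/p_i^0,p_i)$. For $\chi:\R\to\R^2$ we put
\[
 \xi(\chi)=\sum_i\big(\chi^0(x_i)p_i^0+\chi^1(x_i)p_i^1\big).
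\]

Let $\lambda$ be large and let $a>0$ be a small exponent, fixed in the appendix. Put
\[
 \ell=\lambda^{1/2},\qquad D=\lambda^{1-a},\qquad B_y=\{y+jD:j\in\mathbb Z,\ |j|\le\lambda^{2a}\}\quad(0\le y\le D).
\]
Choose the cuts $Y_{B_y}$ of width $\ell$ as translates of each other. They define an isometry
\[
 \Gamma:\Hi\to L^2([0,D],\mathrm dy/D;\Hi\otimes\dots\otimes\Hi),\qquad(\Gamma\Psi)(y)=Y_{B_y}\Psi .
\]
On the target space, $y$ and the energy-momentum operators of the factors commute. Their joint values determine a configuration: the energy-momentum of factor $i$, if non-zero, is placed at a point $x_i\in B_y$ adjacent to block $i$. So a bounded Borel function $f$ of configurations acts on the target space, and we define
\[
 [f]=1_{E_1}\Gamma^*f\,\Gamma\,1_{E_1}.
\]

\begin{Def}
A function $f$ is \emph{regular of order $R\ge1$} if
\[
 f(\xi)=F(H(\xi),\xi(\chi_1),\dots,\xi(\chi_k)),\qquad k\le C,
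\]
with the following bounds. Each $\chi_j$ is bounded by $R$, has Lipschitz constant at most $R/\lambda$, and is constant on both half-lines $|x|\ge R\lambda$. The smooth function $F$ is supported in a fixed ball, vanishes for $H>E_1-\frac12$, and has $n$-th derivatives $O(R^n)$.
\end{Def}

We write $\approx$ for equality up to an error of norm $O(R^C\lambda^{-\delta})$, where $\delta>0$ depends only on $E$. An operator $A$ on $\Hi_{E_1}$ \emph{has symbol $f$} if $\Gamma A\approx f\,\Gamma1_{E_1}$. Then $A\approx[f]$, so inequalities between real symbols hold for the operators, up to such errors. Symbols respect sums, integrals and products. If $A=A^*$ has the real symbol $f$, Duhamel's formula shows that $\phi(A)$ has the symbol $\phi\circ f$, with the error multiplied by $C\|\phi\|_{C^2}$.

\begin{Prop}\label{prop:calc}
Let $f$ be regular of order $R$.
\begin{enumerate}[(i)]
\item $[f]$ has symbol $f$. Up to $\approx$ it is unchanged if $\lambda$ is replaced by $\lambda'\in[\lambda,2\lambda]$, or if the grids are translated by at most $R\lambda$. If $f=F(H(\xi),P(\xi))$, then $[f]\approx F(\PP)$.
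\end{enumerate}
Let $X$ be a region with at most $C$ components, with finite endpoints in $[-R\lambda,R\lambda]$ and gaps longer than $10D$. Let $\Psi\in\Hi_{E_1}$ and $\|\Psi\|\le1$. The following statements hold with an additional error $C\eps$.
\begin{enumerate}[(i)]
\setcounter{enumi}{1}
\item If $\Psi$ is localized in $X$ up to $\eps$, then the component of $\Gamma\Psi$ with a point outside $X^{3D}$ is $\approx0$. If the component with a point outside $X$ has norm at most $\eps$, then $\Psi$ is localized in $X^{3D}$ up to an error $\approx0$.
\item Let $\Psi$ be localized in $X$ up to $\eps$, and let $B$ consist of the midpoints of the gaps of $X$. Then $Y_B[f]\Psi\approx[f]^\otimes Y_B\Psi$. Here $[f]^\otimes$ is defined with $\Gamma\otimes\dots\otimes\Gamma$, by evaluating $f$ on the union of the configurations.
\item Let $\Psi$ be localized in $X$ up to $\eps$, let $|t|\le R\lambda$, and let the gaps be longer than $4|t|+10D$. Suppose that on each component of $X^{|t|+4D}$ all $\chi_j^0$ are affine and all $\chi_j^1$ are constant. Then $\Gamma\alpha_t([f])\Psi\approx f(\xi_t)\,\Gamma\Psi$.
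\end{enumerate}
\end{Prop}

The proof compares different cuts through their common refinement. It is given in Appendix~\ref{app}.

\subsection{A Relativistic Graf Function}

Let $\kappa=\lambda^{1-\eta}$. The exponent $\eta\in(0,a)$ is taken so small that all errors $O(\lambda^{C\eta-\delta})$ below decay. From now on an error is \emph{negligible} if it is $O(\lambda^{-\delta'})$ for some $\delta'>0$ depending only on $E$. Recall the function $q_{b,v}$ from \eqref{eq:q}.

\begin{Lem}\label{lem:graf}
For $|v|\le2$ and $|b|\le3\lambda^{1+\eta}$ there are uniformly bounded functions $\gamma_{b,v}$ on the configurations of energy at most $E_1$, such that $h\gamma_{b,v}$ is regular of order $C\lambda^\eta$ and the following holds.
\begin{enumerate}[(i)]
\item $\gamma_{b,v}=q_{b,v}$ unless a point lies within $C\kappa$ of $b$.
\item The derivative of $\tau\mapsto\gamma_{b+v\tau,v}(\xi_\tau)$ lies in $[0,C/\kappa]$. It vanishes unless a point of $\xi_\tau$ lies within $C\kappa$ of $b+v\tau$.
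\item For $0\le\tau\le\kappa/C$ the operator $\alpha_\tau([h\gamma_{b,v}])$ has the symbol $h\gamma_{b,v}(\xi_\tau)$.
\end{enumerate}
\end{Lem}

\begin{proof}
We measure positions from $b$, and lengths and times in units of $\kappa$. Put $\beta=m/4$ and $b_j=j\beta$ for $|j|\le j_0$, where $b_{j_0}^2/2>E_1b_{j_0}+\beta^2$. Let $\vartheta$ be a smooth step from $0$ to $1$ which is constant on both sides of $[-\beta/4,\beta/4]$. Define
\[
 s_j=\sum_ip_i^0\big((x_i-b_j)_+-(x_i)_+\big)-\tfrac12b_j^2,\qquad
 \Pi_j=\sum_i\vartheta(x_i-b_j)(p_i^1-vp_i^0).
\]
Call $j$ \emph{leading} if $s_j>\max_ks_k-\beta^2/2$. As $s_0=0$, a leading index satisfies $|j|<j_0$, and then
\[
 \beta^2>s_{j+1}+s_{j-1}-2s_j=\sum_ip_i^0(\beta-|x_i-b_j|)_+-\beta^2 .
\]
Since $p_i^0\ge4\beta$, this shows that
\begin{equation}\label{eq:lead}
 j\text{ leading}\quad\Longrightarrow\quad|x_i-b_j|>\beta/2\ \text{ for all }i .
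\end{equation}
Let $\mathcal M$ be the convolution of $s\mapsto\max_js_j$ with a smooth probability density supported in $\{\max_j|s_j|\le\beta^2/16\}$. It is smooth and convex. Its gradient is a probability vector, vanishes in the non-leading entries, and depends only on the differences of the leading entries. Put
\[
 \gamma_{b,v}=\nabla\mathcal M(s)\cdot\Pi .
\]
If no point is near $b$, all $\Pi_j$ equal $q_{b,v}$. This gives (i). Under free motion relative to the line $b+v\tau$, \eqref{eq:lead} gives $\dot\Pi_j=0$ and $\dot s_j-\dot s_k=\Pi_j-\Pi_k$ for leading $j,k$. Hence $\dot\gamma=\Pi\cdot\nabla^2\mathcal M(s)\Pi$, which proves (ii).

For (iii) let $\Psi\in\Hi_{E_1}$ be a unit vector. By Proposition~\ref{prop:calc}(i) we may replace it by $h_1(H)\Psi$, with $h_1=1$ on $\supp h$ and $h_1$ supported below $E_1-\frac12$. Put $\zeta=\beta/(8N+4)$. By Proposition~\ref{prop:empty} and Lemma~\ref{lem:loc} there is a set $B$ of boundedly many points, with spacings between $\zeta/2$ and $2\zeta$ and extending beyond $\pm(b_{j_0}+3\beta)$, such that $\Psi\approx V\Omega$ with a contraction $V\in\Al((B^{2\ell})^c)$. In \eqref{eq:VL} the terms with $|\Lambda|>N$ are $\approx0$ on $\Omega$, by \eqref{eq:interf}. So it suffices to treat one vector $h_1(H)V_\Lambda\Omega$ with $|\Lambda|\le N$.

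This vector is localized in the $\zeta/10$-neighbourhood $X$ of the blocks in $\Lambda$. If $\tau\le\zeta/20$, the gaps of $X$ are as required in Proposition~\ref{prop:calc}(iv). The bounded components of $X'=X^{\tau+4D}$ are shorter than $\beta/2$, and the unbounded ones are further than $\beta$ from all $b_j$. Choose a point $z$ in each component of $X'$. On that component replace $(x-b_j)_+$ by $(x-b_j)1_{z>b_j}$ and $\vartheta(x-b_j)$ by $1_{z>b_j}$, for all $j$, and interpolate linearly across the gaps. For configurations in $X'$ this can only lower the $s_j$, apart from a term common to all $j$. By \eqref{eq:lead} it does not affect leading indices. So $\gamma_{b,v}$ is unchanged on these configurations. By Proposition~\ref{prop:calc}(ii) we may use the modified function, and to it Proposition~\ref{prop:calc}(iv) applies.
\end{proof}

\begin{Prop}\label{prop:mono}
\begin{enumerate}[(i)]
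\item Let $\rho\ge0$ be continuous and supported in $[-2,2]$. With $\lambda=t$ put
\[
 Q_\rho(t)=\alpha_t\Big(\Big[h\int\rho(v)\,q_{vt,v}\dd v\Big]\Big).
\]
For smooth non-decreasing $\phi$ and all large $t\le t'$,
\begin{equation}\label{eq:mono}
 \phi(Q_\rho(t'))\ge\phi(Q_\rho(t))-C\|\phi\|_{C^2}\,t^{-\delta'} .
\end{equation}
The strong limits $Q_\rho^+=\lim_{t\to\infty}Q_\rho(t)$ exist. They commute with each other and with $\PP$.
\item Let $\lambda=T$, $I=[-2T^{1+\eta},2T^{1+\eta}]$ and $|v|\le1$. Then
\[
 -CT^{-\delta'}\le\frac1T\Big(\alpha_T\Big(\Big[h\int_Iq_{b+vT,v}\dd b\Big]\Big)-\Big[h\int_Iq_{b,v}\dd b\Big]\Big)\le C .
\]
\end{enumerate}
\end{Prop}

\begin{proof}
{\bf Ad (i).} Fix $\lambda$ and put $G_t=h\int\rho(v)\gamma_{vt,v}\dd v$ for $t\in[\lambda,2\lambda]$. By Lemma~\ref{lem:graf}(ii),(iii), the operator $\alpha_\tau([G_{t+\tau}])$ has a symbol which is at least $G_t$ if $0\le\tau\le\kappa/C$. Hence
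\[
 \phi(\alpha_{t+\tau}[G_{t+\tau}])\ge\phi(\alpha_t[G_t])-C\|\phi\|_{C^2}\lambda^{C\eta-\delta}.
\]
It takes $O(\lambda^\eta)$ such steps to cross $[\lambda,2\lambda]$. As there are at most $N$ points, Lemma~\ref{lem:graf}(i) shows that replacing $\gamma$ by $q$ changes $G_t$ by $O(\kappa/\lambda)$. With Proposition~\ref{prop:calc}(i) this proves \eqref{eq:mono} for $t'\le2t$. The general case follows by dyadic summation. A bounded family of self-adjoint operators which increases up to errors tending to zero converges strongly. Commutativity follows from Proposition~\ref{prop:calc}(i).

{\bf Ad (ii).} Argue in the same way with $G_t=T^{-1}h\int_I\gamma_{b+vt,v}\dd b$ and $0\le t\le T$. By Lemma~\ref{lem:graf}(ii) the symbol increases in one step by an amount between $0$ and $C\tau/T$.
\end{proof}

\section{A Lower Bound for the Pressure}\label{sec:press}

In this section $\lambda=T$ is a power of $2$. Let $\bar x$ be the point of $[-2T^{1+\eta},2T^{1+\eta}]$ closest to $x$, and put
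\[
 A_T=\Big[h\sum_i\bar x_ip_i^1\Big],\qquad S_T=\frac{\alpha_T(A_T)-A_T}T .
\]
The operator $S_T$ is the total pressure, averaged over the time $T$. A single point of energy-momentum $p$ would contribute $\sigma(p)=(p^1)^2/p^0$. Proposition~\ref{prop:mono}(ii) with $v=0$ gives $\|S_T\|\le C$.

A \emph{$T$-state} is a unit vector $\Psi\in\Hi_{E+1}\cap\Omega^\perp$, together with an interval $I$ such that $|I|\le T^{1+\eta}$ and $d_\Psi(I^c)\le1/T$. We let $S_T(\Psi)$ be the expectation of $S_T$ after the midpoint of $I$ has been translated to the origin. By Proposition~\ref{prop:calc}(i),(ii), this number changes negligibly if we double $\lambda$, or move the origin and the ends of the clipping range by $O(T^{1+\eta})$, as long as that range contains $I^{2T}$.

For a centered $T$-state, Proposition~\ref{prop:calc}(iv) gives, up to a negligible error,
\begin{equation}\label{eq:centre}
 \frac1T\Big\langle\Psi,(\alpha_T-\mathrm{id})\Big(\Big[h\sum_i\bar x_ip_i^0\Big]\Big)\Psi\Big\rangle=\langle\Psi,P\Psi\rangle .
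\end{equation}
On the configurations which occur, the integrals in Proposition~\ref{prop:mono}(ii) are equal to $\sum_i(x_i-vt+2T^{1+\eta})(p_i^1-vp_i^0)$, with $t=T$ and $t=0$. Hence
\begin{equation}\label{eq:weak}
 S_T(\Psi)\ge\langle\Psi,(2vP-v^2H)\Psi\rangle-CT^{-\delta'},\qquad|v|\le1 .
\end{equation}
Near $p$ the best choice of $v$ gives the bound $\sigma(p)$. We show that it can be improved outside the countable set $\mathcal T$ of finite sums of positive eigenvalues of $M$.

\begin{Prop}\label{prop:mourre}
Let $p\in\Sigma_m$ have energy $p^0\le E$ and mass not in $\mathcal T$. There are $c>0$ and a neighbourhood $\Delta$ of $p$ such that $S_T(\Psi)\ge\sigma(p)+c$ for all large $T$ and all $T$-states in $\Hi(\Delta)$.
\end{Prop}

We need a measure for the part of a state which forms a single small cluster. For an interval $I$ and $L>0$ define a seminorm by
\[
 \nu_{I,L}(\Psi)^2=\sup\sum_i|\langle A_i\Omega,\Psi\rangle|^2 .
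\]
The supremum is over finite families of intervals $I_1<I_2<\dots$ in $I$, of length at most $L$ and mutual distance at least $1$, and over contractions $A_i\in\Al(I_i)$.

\begin{Lem}\label{lem:nu}
On $\Omega^\perp$ we have $\nu_{I,L}\le C\|\cdot\|$, with $C$ independent of $I$ and $L$. If $\mu>0$ is not an eigenvalue of $M$, then for all $L,\eps>0$ there is a neighbourhood of $\mu$ such that $\nu_{\R,L}(\Psi)\le\eps\|\Psi\|$ whenever $\Psi\in\Hi_{E+1}$ has mass in this neighbourhood.
\end{Lem}

\begin{proof}
By (T1), the Gram matrix of the vectors $(A_i-\omega(A_i))\Omega$ has entries $O(\e^{-m|i-j|})$. This gives the first claim.

Next, $A\mapsto1_{E'}A\Omega$ is compact on $\Al([0,L])$ for every $E'$. Indeed, let contractions $A_n$ tend weakly to zero. By (W3), $\omega(A_n^*\alpha_{(t,x)}(A_n))\to0$ for $x-|t|>L+\ell_*$, because a normal functional on a tensor product is a norm limit of finite sums of products. Any vague limit point of the spectral measures of $A_n\Omega$ is thus a finite measure on the forward cone whose Fourier transform vanishes on an open set. Such a measure is zero.

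Let $\Pi$ be a spectral projection of $M$ with $\Pi\Omega=0$. For $A\in\Lw(0)$, $A'\in\Rw(0)$ and $x>0$, continue the boost invariance of the matrix element to the rapidity $\ii\pi/2$, as in \cite{BL04}. This gives
\[
 |\langle A\Omega,\Pi\,U(0,x)A'\Omega\rangle|=|\langle\e^{\pi K/2}A\Omega,\Pi\,\e^{-xH}\e^{-\pi K/2}A'\Omega\rangle|\le\e^{-mx}\|A\|\|A'\| .
\]
Choose a real Schwartz function $f$ without zeros on $[0,E+1]$ whose Fourier transform is supported in $[-\frac14,\frac14]$. By the last estimate, the Gram matrix of the vectors $\Pi f(H)A_i\Omega$ has entries $O(\e^{-m|i-j|})$, uniformly in $\Pi$. By compactness its entries tend uniformly to zero as $\Pi$ shrinks to the point $\mu$. Hence so does its norm. The second claim follows on writing $\Psi=\Pi f(H)\Psi'$ with $\|\Psi'\|\le C\|\Psi\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mourre}]
On the compact set $\Sigma'=\Sigma_m\cap\{p^0\le E\}$ define
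\[
 \underline S(p)=\sup_{\Delta\ni p\text{ open}}\ \liminf_{T\to\infty}\ \inf\{S_T(\Psi):\Psi\in\Hi(\Delta)\text{ a $T$-state}\}\in(-\infty,\infty].
\]
This function is lower semicontinuous, and $\underline S\ge\sigma$ by \eqref{eq:weak}. We must show $\underline S(p)>\sigma(p)$. By induction we may assume the proposition for energies at most $p^0-m$.

\emph{Step 1: several clusters.} Let $p=p_1+\dots+p_n$ with $n\ge2$ and $p_l\in\Sigma'$. Then $\sum\sigma(p_l)\ge\sigma(p)$, with equality only if the $p_l$ are parallel. In that case their masses add, so one of them is not in $\mathcal T$. Thus $\sum\underline S(p_l)>\sigma(p)$ in all cases. Approximate $\underline S$ from below by an increasing sequence of smooth functions and use compactness. We find a smooth $\phi<\underline S$ on $\Sigma'$, $c>0$ and $0<r_0<\min(1,m)/4$ such that
\begin{equation}\label{eq:phi}
 \sum_{l=1}^n\phi(p_l)\ge\sigma(p)+3c\qquad\text{if }n\ge2,\ p_l\in\Sigma',\ \Big|\sum_lp_l-p\Big|\le2r_0 .
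\end{equation}
Fix finitely many smooth functions $f_\iota$ with $\sum f_\iota^2=1$ on $\Sigma'$. Take their supports so small that, for large $T$, all $T$-states in $\Hi(\supp f_\iota)$ satisfy $S_T(\Psi)\ge\max_{\supp f_\iota}\phi$.

\emph{Step 2: from $T$ to $T/2$.} Let $T=2^k$, and let $\Delta_k$ be the ball of radius $r_0(1+1/k)$ about $p$. Let $\Psi\in\Hi(\Delta_k)$ be a $T$-state with centered interval $I$. By Proposition~\ref{prop:empty} and Lemma~\ref{lem:loc} there is a set $B\subset I$ of boundedly many points, possibly none, with two properties. The components $X_l$ of the region $X=I^T\cap(B^{5T})^c$ are shorter than $T^{1+\eta}/4$. And $\|\Psi-V\Omega\|$ is negligible for some contraction $V\in\Al(X)$.

Take $f\in C_c^\infty(\Delta_{k-1})$ with $0\le f\le1$, equal to $1$ on $\Delta_k$ and with derivatives polynomially bounded in $k$. Since $\|S_T\|\le C$, we may replace $\Psi$ by $\Psi'=f(\PP)V\Omega$. By \eqref{eq:interf} and \eqref{eq:VL},
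\[
 Y_B\Psi'=\sum_{\Lambda\ne\emptyset}\Phi_\Lambda+O(T^{-\infty}),\qquad\Phi_\Lambda=f(\PP^\otimes)V_\Lambda\Omega^\otimes .
\]
Write $\Phi(t)=\e^{-\ii tH^\otimes}\Phi$. We have $S_T=\frac12(S'+\alpha_{T/2}(S'))$ with $S'=\frac2T(\alpha_{T/2}(A_T)-A_T)$. Apply Proposition~\ref{prop:calc}(iii) at the times $0$, $T/2$ and $T$. Since the symbol of $A_T$ is additive at the energies in question and $A_T\Omega=O(T^{-\infty})$, we get up to a negligible error
\begin{equation}\label{eq:add}
 S_T(\Psi)=\frac12\sum_{t\in\{0,T/2\}}\sum_\Lambda\sum_{l\in\Lambda}\langle\Phi_\Lambda(t),S'_l\Phi_\Lambda(t)\rangle ,
\end{equation}
where $S_l'$ acts in the $l$-th factor.

Suppose that $|\Lambda|\ge2$. Then $\PP_l\in\Sigma'$ on $\Phi_\Lambda$ for $l\in\Lambda$. By Proposition~\ref{prop:calc}(i) we may replace $S_l'$ by $\sum_\iota f_\iota(\PP_l)S_l'f_\iota(\PP_l)$. Expand $f_\iota(\PP_l)\Phi_\Lambda(t)=\sum_j\Psi_j\otimes e_j$ in a basis of the other factors. Lemma~\ref{lem:loc}(iii) gives $\sum_jd_{\Psi_j}((X_l^T)^c)=O(T^{-\infty})$. So, apart from a total weight $O(T^{-\infty})$, the $\Psi_j$ are multiples of $T/2$-states in $\Hi(\supp f_\iota)$. By Step 1, the contribution of $\Lambda$ to \eqref{eq:add} is at least
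\[
 \sum_{l\in\Lambda}\langle\Phi_\Lambda,\phi(\PP_l)\Phi_\Lambda\rangle\ge(\sigma(p)+3c)\|\Phi_\Lambda\|^2 ,
\]
up to a negligible error.

If $\Lambda=\{l\}$, then $\Phi_\Lambda$ is a vector $\Psi_l\in\Hi(\Delta_{k-1})$ tensored with vacua. Unless $\|\Psi_l\|\le1/T$, the vectors $\Psi_l(0)$ and $\Psi_l(T/2)$ are multiples of $T/2$-states with interval $X_l^T$. For contractions $A\in\Al(X_l^{4T})$ and $0\le t\le T$, \eqref{eq:inter} gives $\langle A\Omega,\Psi'(t)\rangle=\langle A\Omega,\Psi_l(t)\rangle+O(T^{-\infty})$. The sets $X_l^{4T}$ are well separated and lie in $I^{6T}$. Hence, uniformly in $L$,
\begin{equation}\label{eq:super}
 \sum_l\nu_{X_l^{4T},L}(\Psi_l(t))^2\le\nu_{I^{6T},L}(\Psi(t))^2+CT^{-\delta'} .
\end{equation}

\emph{Step 3: iteration.} Fix a large $T_0=2^{k_0}$, and put $L=T_0^{1+\eta}$ and $C_0=4(\sigma(p)+3c+1)$. We claim that for $k\ge k_0$ all $T$-states in $\Hi(\Delta_k)$ satisfy
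\[
 S_T(\Psi)\ge\sigma(p)+3c-C\sum_{k_0<j\le k}2^{-j\delta'}-C_0\frac{T_0}T\sum_{t\in T_0\mathbb Z\cap[0,T)}\nu_{I^{6T},L}(\Psi(t))^2 ,
\]
with $C$ independent of $k_0$. For $k=k_0$ this holds because $S_T(\Psi)\ge-1$, while $\nu_{I,L}(\Psi)\ge\frac12$ by Lemma~\ref{lem:loc}(i). For the induction step, insert the claim for $T/2$ into the terms of \eqref{eq:add} with $|\Lambda|=1$ and use \eqref{eq:super}.

Now choose $k_0$ so that the term with the sum over $j$ is at most $c$. The mass of $p$ is not an eigenvalue. So Lemma~\ref{lem:nu} gives a neighbourhood $\Delta\subset\bigcap_k\Delta_k$ of $p$ on which the last term is at most $c$ as well.
\end{proof}

\section{Wave Operators and Completeness}\label{sec:wave}

\subsection{Gaps Stay Open}

Fix a velocity window $[v_0-\eps,v_0+\eps]\subset[-2,2]$. In each of its two outer quarters choose $N+1$ smooth functions $\rho_i$ with disjoint supports and integral one. For a configuration at time $t$ put
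\[
 z_i=\int\rho_i'(v)\,q_{vt,v}\dd v .
\]
We take each $\supp\rho_i$ to be an interval. If it contains no $x_k/t$, then $z_i$ is the energy to the right of it. For configurations of energy at most $E_1$ each quarter contains such an interval. Therefore:
\begin{itemize}
\item[(a)] If no $x_k/t$ lies in the window, all $z_i$ are equal.
\item[(b)] If $|z_i-z_j|<m$ for all $i,j$, then no $x_k/t$ lies within $\eps/2$ of $v_0$, and one of the $z_i$ is the energy to the right of $v_0t$.
\end{itemize}
Let $Q(t)=(Q_1(t),\dots,Q_{4N+4}(t))$ be the operators of Proposition~\ref{prop:mono}(i) whose weights are the positive and negative parts of the $\rho_i'$. The $z_i$ are linear functions on the space $\R^{4N+4}$ of their values. A bounded open box in this space is called \emph{small} if $|z_i-z_j|<m$ on its closure. For a product function $g=\prod_jg_j$ we write $g(Q(t))=\prod_jg_j(Q_j(t))$. The order of the factors has a negligible effect.

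On $\Hi\otimes\Hi$ put $\hat Q_j(t)=Q_j(t)\otimes1+1\otimes Q_j(t)$. These operators also satisfy \eqref{eq:mono}, as one sees by changing the time in one factor while diagonalizing the other. With a cut of width $t^{1/2}$, define the unitaries
\[
 Z_t=(U(t)\otimes U(t))\,Y_{\{v_0t\}}\,U(t)^* .
\]
Let $\Phi\in\Hi_{E+2}$, and let $U(t)^*\Phi$ be localized in $\{|x-v_0t|\ge\eps t/10\}$ up to $\eps'$. By Proposition~\ref{prop:calc}(i),(iii),
\begin{equation}\label{eq:ZQ}
 Z_t\,g(Q(t))\Phi\approx g(\hat Q(t))Z_t\Phi ,
\end{equation}
with an additional error $C\eps'$. Fix a smooth $h_0$ which equals $1$ on $[0,E+1]$ and is supported below $E+2$.

\begin{Lem}\label{lem:trap}
Let $g$ be a smooth product function with compact support in a small box. For $t\ge t_0$ there is a product function $\phi$, whose factors take values in $[0,1]$ and equal $1$ on the sides of the box, such that
\[
 \big\|\big(Z_t\,\phi(Q(t))-\phi(\hat Q(t))Z_{t_0}\big)\,g(Q(t_0))h_0(H)\big\|\le Ct_0^{-\delta'} .
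\]
\end{Lem}

\begin{proof}
Take $t_k=(1+\eps/20)^kt_0$, with the last step shortened so that $t_n=t$. In this proof $\simeq$ denotes equality up to $O((k+1)^Ct_k^{-\delta'})$, or up to a sum of such errors over $k$.

Choose non-decreasing functions $\phi^-_{jk}$ and non-increasing functions $\phi^+_{jk}$, with values in $[0,1]$ and equal to $1$ on the $j$-th side of the box, such that
\[
 \phi^-_{j,k+1}=1\text{ on }\supp\phi^-_{jk},\qquad\phi^+_{jk}=1\text{ on }\supp\phi^+_{j,k+1}.
\]
With transition widths proportional to $(k+1)^{-2}$, their derivatives are polynomially bounded in $k$, and all products $\prod_j\phi_{jk}^+\phi_{jk}^-$ can be supported in one small box. Put $F_k^\pm=\prod_j\phi_{jk}^\pm(Q_j(t_k))$ and $G_k=F_k^+F_k^-$.

By \eqref{eq:mono}, the positive contraction $1-\phi^-_{j,k+1}(Q_j(t_{k+1}))$ is bounded above by the same function of $Q_j(t_k)$, up to an admissible error. The latter annihilates $\phi^-_{jk}(Q_j(t_k))$. The same argument applies to $1-\phi_{jk}^+$ with the two times exchanged. Hence
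\[
 F^-_{k+1}F^-_k\simeq F^-_k,\qquad F^+_{k+1}F^+_k\simeq F^+_{k+1}.
\]
The first relation gives $G_{k+1}G_k\simeq F^+_{k+1}G_k$. Using it from the left, and then the second relation from the right, we find
\begin{equation}\label{eq:prod}
 G_n\cdots G_0\simeq F_n^+\cdots F_0^+F_0^-\simeq F_n^+F_0^- .
\end{equation}
The same holds for the operators $\hat G_k,\hat F_k^\pm$ built from $\hat Q$.

For a unit vector $\Psi$ let $\Phi_k=h_0(H)G_k\cdots G_0\,g(Q(t_0))\Psi$, where $k\ge-1$ and $t_{-1}=t_0$. By (b) and Proposition~\ref{prop:calc}(ii), $\Phi_k\simeq V\Omega$ with $V\in\alpha_{t_k}\Al(\{|x-v_0t_k|\ge\eps t_k/3\})$. At time $t_{k+1}$ this operator is still localized at distance $\eps t_{k+1}/10$ from $v_0t_{k+1}$. Therefore $Z_{t_k}\Phi_k\simeq V\Omega^\otimes\simeq Z_{t_{k+1}}\Phi_k$, and \eqref{eq:ZQ} gives
\[
 Z_{t_{k+1}}\Phi_{k+1}\simeq\hat G_{k+1}Z_{t_k}\Phi_k .
\]
Iterating and using \eqref{eq:prod}, we get $Z_tF_n^+F_0^-\Phi_{-1}\simeq\hat F_n^+\hat F_0^-Z_{t_0}\Phi_{-1}$. Finally $F_0^-\Phi_{-1}\simeq\Phi_{-1}$, and by \eqref{eq:ZQ} also $\hat F_0^-Z_{t_0}\Phi_{-1}\simeq Z_{t_0}\Phi_{-1}$.
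\end{proof}

\begin{Prop}\label{prop:conv}
\begin{enumerate}[(i)]
\item For $g$ as in Lemma~\ref{lem:trap} and $\Psi\in\Hi_{E+1}$, the vectors $Z_t\,g(Q^+)\Psi$ converge as $t\to\infty$.
\item Let $\Phi=\Phi_-\otimes\Phi_+$ have energy at most $E$, where $\Phi_-\in\Hi^+((-\infty,v_0-2\eps])$ and $\Phi_+\in\Hi^+([v_0+2\eps,\infty))$. Then $Z_t^*\Phi$ converges.
\end{enumerate}
\end{Prop}

\begin{proof}
A product $F$ of $n$ positive contractions satisfies
\begin{equation}\label{eq:contr}
 \|F\Phi-\Phi\|^2\le n(\|\Phi\|^2-\|F\Phi\|^2).
\end{equation}
Write $F=\phi(Q(t))$ and $\hat F=\phi(\hat Q(t))$, with $\phi$ from Lemma~\ref{lem:trap}. Below $o(1)$ refers to $t_0\to\infty$, uniformly in $t\ge t_0$.

{\bf Ad (i).} Let $\Psi_1=g(Q^+)\Psi=g(Q(t_0))\Psi+o(1)$. Each factor of $\phi$ dominates a fixed continuous function which equals $1$ on the support of the corresponding factor of $g$. So $F\Psi_1=\Psi_1+o(1)$, by strong convergence of $Q(t)$. The lemma gives $Z_t\Psi_1=\hat FZ_{t_0}\Psi_1+o(1)$. By unitarity and \eqref{eq:contr}, $Z_t\Psi_1=Z_{t_0}\Psi_1+o(1)$.

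{\bf Ad (ii).} By (a) and Proposition~\ref{prop:calc}(ii), all $z_i$ coincide on the spectral support of $\Phi$ for $\hat Q^+$. A partition of unity writes $\Phi$ as a finite sum of vectors $\Phi_1=g(\hat Q^+)\Phi$, with $g$ as in the lemma. Up to $o(1)$, the vector $Z_{t_0}^*\Phi$ equals $A_-(t_0)A_+(t_0)\Omega$, where $A_\pm(t)\Omega\to\Phi_\pm$, and it is fixed by $h_0(H)$. Put $\Psi_1=g(Q(t_0))h_0(H)Z_{t_0}^*\Phi$. Then $Z_{t_0}\Psi_1=\Phi_1+o(1)$ by \eqref{eq:ZQ}, and $\hat F\Phi_1=\Phi_1+o(1)$ as in (i). The lemma gives $Z_tF\Psi_1=\Phi_1+o(1)$. By \eqref{eq:contr}, $F\Psi_1=\Psi_1+o(1)$. Thus $Z_t^*\Phi_1=Z_{t_0}^*\Phi_1+o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

{\bf Ad (i).} By Lemma~\ref{lem:loc}(i), $\Psi\in\Hi^+(J)$ if and only if $d_{U(t)^*\Psi}((tJ^\eps)^c)\to0$ for all $\eps>0$. So $\Hi^+(J)$ is a closed translation invariant subspace, and one may take $\|A(t)\|\le\|\Psi\|$.

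Let $M\Psi=\mu\Psi$ and $\Psi=\tilde f(P)\Psi$, where $\tilde f\in C_c^\infty(\R)$ has velocities in $J^{\eps/3}$. Let $f$ be the positive-energy Klein--Gordon solution of mass $\mu$ with wave packet $\tilde f$. For local $A$, the operator $\int f(t,x)\alpha_{(t,x)}(A)\dd x$ maps $\Omega$ to $\tilde f(P)\e^{\ii t(H-\sqrt{P^2+\mu^2})}A\Omega$. This vector is within $\|\tilde f\|_\infty\|A\Omega-\Psi\|$ of $\Psi$ for all $t$, and $A\Omega$ can be arbitrarily close to $\Psi$. By non-stationary phase the integral can be restricted to $tJ^{\eps/2}$ up to $O(t^{-\infty})$, and its norm is $O(t)$. Lemma~\ref{lem:loc}(i) gives $d_{U(t)^*\Psi}((tJ^\eps)^c)\to0$. By linearity and density, $\Psi_k\in\Hi^+(J_k)$.

The operators $A_k(t)$ commute and are bounded, so the limit does not depend on their choice. Its existence follows by induction on $n$. Indeed, put $\Phi_-=\Psi_n$ and $\Phi_+=\Psi_1\times\dots\times\Psi_{n-1}$, and take a narrow window between $J_n$ and $J_{n-1}$. Then $A_1(t)\cdots A_n(t)\Omega-Z_t^*(\Phi_-\otimes\Phi_+)\to0$. Since $E$ is arbitrary and vectors of bounded energy are dense in each $\Hi^+(J)$, Proposition~\ref{prop:conv}(ii) applies.

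By boost covariance $P/H$ has no eigenvalues on $\Omega^\perp$. To compute scalar products we may therefore assume that any two of the intervals $J_k,J'_l$ are equal or disjoint. The formula then follows from (T1), because $\omega(A_k(t))\to0$. Translations act on scattering states factor by factor, so $\Hi^\out$ is translation invariant.

\medskip\noindent
{\bf Ad (ii).} Suppose that $\mathscr K=(\Hi^\out)^\perp\ne0$. Let $E_0$ be the infimum of the energy on $\mathscr K$, and take $E=E_0+m$. The mass operator has no eigenvectors in $\mathscr K$, and $\mathcal T$ is countable. So the spectrum of $\PP$ on $\mathscr K$ contains a point $p$ with $p^0<E_0+m/4$ and mass not in $\mathcal T$. Take $c$ and $\Delta$ from Proposition~\ref{prop:mourre}. We may assume that $\Delta$ is a ball about $p$ of radius $r\le\min(1,m,c)/20$. Let $\Psi\in\mathscr K$ be a unit vector with spectral support in the interior of $\Delta$.

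\emph{A gap opens.} We can approximate $\Psi$ by unit vectors $\Psi'=f(\PP)A\Omega$ with $f\in C_c^\infty(\Delta)$ and local $A$. These are $T$-states with interval $[-T^{1/2},T^{1/2}]$ for all large $T$. Consider the random configuration described by $\Gamma U(T)^*\Psi'$, and put $u_i=x_i/T$ and $v=p^1/p^0$. By Proposition~\ref{prop:calc} we may restrict to the event that all $|u_i|\le\frac32$ and that the total energy-momentum is within $2r$ of $p$. Proposition~\ref{prop:mourre} and \eqref{eq:centre} give
\[
 \Ex\sum_iu_i(p_i^1-vp_i^0)\ge\sigma(p)+c-v\langle\Psi',P\Psi'\rangle-o(1)\ge c-r-o(1).
\]
On the other hand the sum is at most $6r+2E_1(\max u_i-\min u_i)$. There are at most $N$ points. So there is $c'>0$, independent of $\Psi'$, such that for large $T$ two consecutive $u_i\in[-\frac32,\frac32]$ differ by at least $c'$, with probability at least $c'$. The same then holds for $\Psi$, with probability at least $c'/2$.

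Among finitely many windows we thus find one with the following property. Along a sequence of times, and with probability bounded below, the window is empty and there are points on both sides of it. On this event all $z_i$ are equal and lie in $[m,p^0+2r-m]$. By strong convergence of $Q(t)$, the spectral measure of $\Psi$ for $Q^+$ charges this closed set. Choose a point of the set in the support of the measure, and a small box around it on which $m/2<z_i<p^0-m/2$. Take $g\ge0$ as in Lemma~\ref{lem:trap}, positive at this point. Then
\[
 \Psi_1=g(Q^+)\Psi\quad\text{satisfies}\quad\langle\Psi,\Psi_1\rangle>0 .
\]
We obtain a contradiction by showing that $\Psi_1\in\Hi^\out$.

\emph{Both sides have lower energy.} Let $\Phi=\lim Z_t\Psi_1$. By (b), the configuration of $\Psi_1$ at time $t$ has a gap around $v_0t$ and points on both sides of it, up to $o(1)$. So there is a bounded family
\[
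 V_t\in\alpha_t\big(\Lw((v_0-\eps/3)t)\vee\Rw((v_0+\eps/3)t)\big)\quad\text{with}\quad V_t\Omega\to\Psi_1,\quad V_t\Omega^\otimes\to\Phi .
\]
By \eqref{eq:interf} the energy of $\Phi$ is at most $p^0+r$. Put $V_t'=(\mathrm{id}\otimes\omega)(V_t)$. The component of $\Phi$ in $\Hi\otimes\Omega$ has squared norm
\[
 \lim\langle V_t'\Omega^\otimes,V_t\Omega^\otimes\rangle=\lim\langle h_0(H)V_t'\Omega,\Psi_1\rangle .
\]
This is zero by Proposition~\ref{prop:calc}(ii), since the first vector has no point to the right of $v_0t$ and the second has one. Likewise $\Phi\perp\Omega\otimes\Hi$. So in $\Phi$ each factor has energy at most $p^0+r-m<E_0$, and therefore $\Phi\in\Hi^\out\otimes\Hi^\out$.

\emph{Conclusion.} The space $\Hi^\out$ is spanned by scattering states whose velocity intervals avoid $v_0$. Let $\Phi_\pm$ be two of them. If $\Phi_-$ contains a velocity above $v_0$, or $\Phi_+$ a velocity below $v_0$, then (T1) gives $\langle\Phi_-\otimes\Phi_+,V_t\Omega^\otimes\rangle\to0$. So $\Phi$ lies in the closed span of the remaining products. For these, $Z_t^*(\Phi_-\otimes\Phi_+)$ converges to a scattering state by part (i). Hence $\Psi_1=\lim Z_t^*\Phi\in\Hi^\out$, which is the contradiction.

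The statements for $t\to-\infty$ follow by passing to $U(-t,x)$ on the complex conjugate Hilbert space. \qed

\begin{Rem}\label{rem:hr}
For an isolated mass shell, let $B_k,B_k^\perp$ be the creation-operator approximants of \cite{Du18} at time $t$, with $B_k\Omega=B_k^\perp\Omega=\Psi_k$. They are polynomially bounded, and are localized in wedges up to rapidly decreasing errors. So (T1) gives
\[
 \|B_1\cdots B_{n-1}(B_n^\perp-A_n(t))\Omega\|=\|B_1\cdots B_{n-1}\Omega\|\,\|\Psi_n-A_n(t)\Omega\|+o(1)\to0 .
\]
Commuting $A_n(t)$ to the left and iterating, we see that our scattering states are those of \cite{Du18}. For almost local $B_k=B_k^\perp$ they are those of Haag and Ruelle.
\end{Rem}

\section{The $\Pol(\varphi)_2$ Models}\label{sec:model}

\subsection{Results from Constructive Field Theory}

Let $\varphi,\pi$ be the time-zero free fields of mass one on Fock space. For a bounded interval $I$, let $\Al_0(I)$ be the factor generated by their Weyl operators with test functions supported in $I$. These algebras satisfy Haag duality \cite{Ar64}. For a smooth cutoff $0\le u\le1$ of compact support let $H_g(u)=H_0+g\int u(x)\wick{\Pol(\varphi(x))}\dd x$. There is $g_0>0$ such that the following facts hold for $0\le g\le g_0$. See \cite{Su12} for a survey.

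\begin{itemize}
\item[(P1)] {\bf Dynamics} \cite{GJ70a,Ro70}. $H_g(u)$ is essentially self-adjoint on $C^\infty(H_0)$, and $\operatorname{Ad}\e^{\ii tH_g(u)}$ maps $\Al_0(I)$ into $\Al_0(I^{|t|})$. If $u=1$ on $I^{|t|}$, this map does not depend on $u$ and is denoted by $\alpha_t^g$. The algebra $\Al_0(I)$ is generated by the operators $\alpha_t^g(\e^{\ii\varphi(f)})$ with $(\supp f)^{|t|}\subset I$.
\item[(P2)] {\bf Vacuum} \cite{GJ70b,GJS74}. The infinite-volume vacuum $\omega_g$ is normal on each $\Al_0(I)$. Its representation space $\Hi$ carries a Wightman theory with unique vacuum and mass gap at least $\frac12$. This theory is the Osterwalder--Schrader reconstruction of a Euclidean measure, with expectation $\Ex$. Haag duality for bounded intervals holds on $\Hi$ \cite{Dr79}.
\item[(P3)] {\bf Energy bounds} \cite{GJ72,GRS73,He76}. For real $f$ supported in a fixed interval, the forms $\varphi(f)$, $\varphi(f')$, $\pi(f)$ and $j(f)=g\wick{\Pol'(\varphi)}(f)$ lie between $\pm C\|f\|_\infty(H+1)$, with $C$ independent of $g$. The field equations $\ii[H,\varphi(f)]=\pi(f)$ and $\ii[H,\pi(f)]=\varphi(f''-f)-j(f)$ hold \cite{Sch74}. By the commutator theorem, the generators $\varphi(f),\pi(f)$ of the Weyl operators are then $H$-bounded, with bounds $C\|f\|_{C^2}$.
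\item[(P4)] {\bf Euclidean estimates.} The Euclidean measure satisfies the FKG inequality, also after a linear perturbation of the action \cite{GRS75}. Let $\mathsf p(s)$ be the pressure for the interaction $g\Pol(\varphi)-s\varphi$. It is differentiable at $s=0$, by the cluster expansion \cite{GJS74}. For real bounded $f$ of compact support in $\R^2$ one has the chessboard estimate \cite{FS77} and the gradient bound \cite{FSS76,He76},
\[
 \log\Ex\,\e^{\varphi(f)}\le\int\big(\mathsf p(f(z))-\mathsf p(0)\big)\dd^2z,\qquad\log\Ex\,\e^{\varphi(\partial_tf)}\le\tfrac12\|f\|_2^2 .
\]
\end{itemize}

We identify $\Al_0(I)$ with its image on $\Hi$. Let $\mathfrak M$ be generated by the algebras with $I\subset[0,\infty)$. Then (W1) and (W2) follow from (P1), (P2) and the Reeh--Schlieder theorem. Theorem~\ref{thm:model} thus follows from Propositions~\ref{prop:W3} and~\ref{prop:W4} below.

\begin{Lem}\label{lem:cpt}
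Fix $E$ and $I$. The restrictions to $\Al_0(I)$ of the vector states of energy at most $E$, for all $g\in[0,g_0]$, form a relatively norm compact set. Moreover $\omega_g\to\omega_0$ in norm on $\Al_0(I)$ as $g\to0$.
\end{Lem}

\begin{proof}
Embed a neighbourhood of $I$ in a circle. Let $\tilde\varphi,\tilde\pi$ be an independent free field of mass one on the circle, with vacuum $\tilde\Omega$. Take smooth functions with $\chi^2+\tilde\chi^2=1$, where $\chi=1$ on $I$ and $\chi$ is supported in the neighbourhood. The fields $\varphi(\chi f)+\tilde\varphi(\tilde\chi f)$ and $\pi(\chi f)+\tilde\pi(\tilde\chi f)$ satisfy the canonical commutation relations on the circle, and equal $\varphi,\pi$ on $I$. Let $e_k$ be the normalized Fourier modes and $\mu_k=\sqrt{1+k^2}$. The annihilation operators of these fields are $a_k=b_k+\tilde b_k$, where
\[
 b_k=(2\mu_k)^{-1/2}\big(\mu_k\varphi(\chi e_k)+\ii\pi(\chi e_k)\big)
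\]
and $\tilde b_k$ is analogous. The field equations give
\[
 (H+\mu_k)b_k-b_kH=-(2\mu_k)^{-1/2}\big(\varphi(\chi''e_k)-2\varphi((\chi'e_k)')+j(\chi e_k)\big).
\]
By (P3) the bracket is form bounded by $H+1$, uniformly in $k$. Multiply by $(H+\mu_k)^{-1}$ on the left and by $1_E$ on the right. For $\mu_k\ge2E$ this gives $\|b_k1_E\|\le C/\mu_k$. The remaining modes are covered by (P3) directly, and the same argument applies to $\tilde b_k$. So for unit vectors $\Psi\in\Hi_E$
\[
 \sum_k\mu_k^{1/2}\|a_k(\Psi\otimes\tilde\Omega)\|^2\le C .
\]
The induced states of the circle field therefore have finite particle number, and are given by density matrices on its Fock space \cite[Sec.~5.2]{BR97}. These form a relatively compact set in trace norm, because $\sum\mu_k^{1/2}a_k^*a_k$ has compact resolvent there. By (P3) the identification extends from trigonometric polynomials to all smooth test functions. Restricting to those supported in $I$ and using Kaplansky's density theorem, we get the first claim.

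Let $\omega'$ be a limit point of $\omega_g$ as $g\to0$, in norm on every $\Al_0(I)$. Since $\e^{\ii tH_g(u)}\to\e^{\ii tH_0}$ strongly, $\omega'$ is a ground state of the free dynamics. It is translation invariant, and by (P3) its two-point function is tempered. Positivity of the energy then forces the free annihilation operators to vanish on its cyclic vector. Thus $\omega'=\omega_0$.
\end{proof}

\subsection{The Split Property for Wedges}

We construct a unitary on three copies of the theory which acts trivially on the left and permutes the copies on the right. The point is that a slow twist of the copies costs less energy than the mass gap.

\begin{Prop}\label{prop:W3}
For small $g$, assumption {\rm(W3)} holds and $\Al(I)=\Al_0(I)$ for all bounded intervals.
\end{Prop}

\begin{proof}
Until the last paragraph, all algebras, states and Hamiltonians refer to three independent copies. Let $\mathsf R(x)\in\mathrm{SO}(3)$ be the rotation about $(1,1,1)$ by the angle $\theta(x/L)$. Here $\theta$ is smooth, $\theta=0$ on $(-\infty,0]$ and $\theta=2\pi/3$ on $[1,\infty)$. The map $(\varphi,\pi)\mapsto(\mathsf R\varphi,\mathsf R\pi)$ is a Bogoliubov transformation. Its antilinear part has the momentum kernel $\hat{\mathsf R}(k-k')(\mu_k-\mu_{k'})/\sqrt{\mu_k\mu_{k'}}$, up to a constant. As $|\mu_k-\mu_{k'}|\le|k-k'|$, its Hilbert--Schmidt norm is at most $C\|\mathsf R'\|_2=O(L^{-1/2})$. By Shale's theorem \cite{Sh62} the map is implemented on Fock space by a unitary $\Theta$. We fix $L$ so large, and the phase so, that $\|\Theta\Omega_0-\Omega_0\|\le1/100$ for the Fock vacuum $\Omega_0$.

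The automorphism $\tau=\operatorname{Ad}\Theta$ preserves every $\Al_0(I)$. It is trivial on $x\le0$ and is the cyclic permutation on $x\ge L$. For $0\le t\le16$ and a cutoff $u$ equal to $1$ on $[-50,L+50]$, put
\[
 w_g(t)=\Theta^*\e^{\ii tH_g(u)}\Theta\,\e^{-\ii tH_g(u)} .
\]
By (P1) and the permutation symmetry of $H_g(u)$, this operator commutes with all local algebras outside $I=[-16,L+16]$. By Haag duality it lies in $\Al_0(I)$.

It does not depend on $u$. Indeed, let $u'\ge u$. By the Trotter formula, $\e^{\ii tH_g(u')}\e^{-\ii tH_g(u)}$ is a strong limit of products of two kinds of unitaries: those localized to the left of $I$, and permutation invariant ones localized to the right of $I$. So it commutes with $\Theta$ and with $w_g(t)$, which proves the claim.

Write $A^{[n]}$ for the spatial translate of $A$ by $n$. The unitary $\Theta_n=\Theta(\Theta^{[n]})^*$ lies in $\Al_0([0,n+L])$ by Haag duality, so it acts in the representation of $\omega_g$. For large $n$, a computation on Fock space with a large cutoff gives
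\[
 \Theta_n^*\alpha_t^g(\Theta_n)=w_g(t)\,\tau(w_g(t)^*)^{[n]} .
\]
By translation invariance of $\omega_g$,
\[
 \|(\e^{\ii tH}-1)\Theta_n\Omega\|\le\|(w_g(t)-1)\Omega\|+\|(\tau(w_g(t)^*)-1)\Omega\| .
\]
The right side does not depend on $n$. For $g=0$ it is at most $\frac18$, by the choice of $\Theta$. It is continuous at $g=0$, by Lemma~\ref{lem:cpt} and the strong convergence $w_g(t)\to w_0(t)$. So for small $g$ its mean over $t\in[0,16]$ is at most $\frac14$. By the mass gap, the mean of $\e^{\ii tH}$ is within $\frac14$ of the projection onto $\Omega$. Hence
\[
 |\langle\Omega,\Theta_n\Omega\rangle|\ge\tfrac12\qquad\text{for all large }n .
\]
A weak limit point $\Theta_\infty$ of the $\Theta_n$ is therefore non-zero. It satisfies $\Theta_\infty A=\tau(A)\Theta_\infty$ for all local $A$, so by irreducibility it is a multiple of a unitary.

Return to one copy, and let $\Lw_0(a)$ be generated by the $\Al_0(I)$ with $I\subset(-\infty,a]$. For $A\in\Lw_0(0)$ and $A'\in\Rw(L)$, our unitary maps $AA'\otimes1\otimes1$ to $A\otimes A'\otimes1$, if the copies are suitably numbered. Thus $\Lw_0(0)\vee\Rw(L)\cong\Lw_0(0)\bar\otimes\Rw(L)$. As in \cite[Prop.~2.5]{Mu98}, Haag duality and irreducibility now give
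\[
 \Lw(0)=\bigcap_n\Al_0([0,n])'=\bigcap_n\big(\Lw_0(0)\vee\Rw(n)\big)=\Lw_0(0).
\]
This proves (W3). Haag duality then gives $\Al(I)=\Al_0(I)$.
\end{proof}

\subsection{Absence of a Second Phase}

\begin{Prop}\label{prop:W4}
For $g$ as in Proposition~\ref{prop:W3}, assumption {\rm(W4)} holds.
\end{Prop}

\begin{proof}
Let $F_1,\dots,F_k$ be real bounded Lipschitz functions of time-zero fields $\varphi(f_j)$ with $f_j\in C_c^\infty(\R)$. Let $z_1,\dots,z_{k-1}>0$ and $t=\sum z_j$. Put $c(z)=\omega(F_1\e^{-z_1H}F_2\cdots\e^{-z_{k-1}H}F_k)$. We first show that
\begin{equation}\label{eq:BL}
 \hat G_L=\frac1L\int_0^LF_1^{[x]}\e^{-z_1H}F_2^{[x]}\cdots\e^{-z_{k-1}H}F_k^{[x]}\dd x-c(z)\,\e^{-tH}\longrightarrow0
\end{equation}
in norm as $L\to\infty$.

The operator $\hat G_L$ corresponds to a bounded centered random variable in a Euclidean time strip of width $t$. Let $G_1,\dots,G_{2n}$ be its copies in consecutive strips, alternately reflected in time. If $\Phi$ comes from a bounded function of the positive-time fields, then $\langle\Phi,(\hat G_L^*\hat G_L)^n\Phi\rangle\le C_\Phi\,\Ex\prod_i|G_i|$. Such $\Phi$ are dense, so
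\begin{equation}\label{eq:refl}
 \|\hat G_L\|\le\limsup_{n\to\infty}\Big(\Ex\prod_{i=1}^{2n}|G_i|\Big)^{1/2n}.
\end{equation}

Let $Y=L\sum_i\pm G_i$, with any choice of signs. By the Lipschitz property there is a centered linear function $X$ of the field such that $X+Y$ and $X-Y$ are increasing. We can take a sum of $O(n)$ sharp-time fields, each with a bounded non-negative test function whose support has length $O(L)$. Write $\langle\cdot\rangle_Z$ for the expectation with normalized weight $\e^Z$, and let $s>0$. The density of $\langle\cdot\rangle_{sY}$ is decreasing with respect to $\langle\cdot\rangle_{sX}$ and increasing with respect to $\langle\cdot\rangle_{-sX}$. The same is true of $\Ex$. By FKG, both expectations of an increasing function lie between its expectations in $\langle\cdot\rangle_{\pm sX}$. Applied to $X\pm Y$, this gives
\[
 |\langle Y\rangle_{sY}|\le\langle X\rangle_{sX}-\langle X\rangle_{-sX}.
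\]
Logarithmic moment generating functions of centered variables are convex and non-negative. Hence
\[
 \log\Ex\,\e^{sY}\le s\langle Y\rangle_{sY}\le\log\Ex\,\e^{2sX}+\log\Ex\,\e^{-2sX}.
\]
A delta function in time is the sum of a test function and the derivative of a bounded function of compact support. So $X=\varphi(f)-\Ex\varphi(f)+\varphi(\partial_t\tilde f)$, where $f,\tilde f$ are bounded and have supports of area $O(nL)$. The first bound in (P4) forces $\mathsf p'(0)$ to be the mean of the field. With the Schwarz inequality, (P4) thus gives
\[
 \log\Ex\,\e^{sY}\le o(s)\,nL\qquad(s\to0),
\]
uniformly in $n$ and $L\ge1$. For each $\eps>0$ there is therefore $c>0$ such that $\sum_i|G_i|>2n\eps$ has probability at most $4^n\e^{-cnL}$. It follows that $\Ex\prod_i|G_i|\le\eps^{2n}+(C\e^{-cL})^n$. With \eqref{eq:refl} this proves \eqref{eq:BL}.

Now take unit vectors $\Psi_n\in\Hi_E$ and $L_n\to\infty$. By Lemma~\ref{lem:cpt}, a subsequence of the states $L_n^{-1}\int_0^{L_n}\langle\Psi_n,\alpha_{(0,x)}(\cdot)\Psi_n\rangle\dd x$ converges in norm on every $\Al_0(I)$ to a locally normal state $\omega'$. We must show $\omega'=\omega$. The functions
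\[
 z\longmapsto\frac1{L_n}\int_0^{L_n}\big\langle\Psi_n,F_1^{[x]}\e^{-z_1H}F_2^{[x]}\cdots F_k^{[x]}\,\e^{(H-E)\sum z_j}\Psi_n\big\rangle\dd x
\]
are analytic and uniformly bounded for $\operatorname{Re}z_j>0$. By \eqref{eq:BL} they converge at real points to $\e^{-E\sum z_j}c(z)$. By Vitali's theorem they converge everywhere, and so their boundary values converge as distributions. Hence $\omega'$ and $\omega$ agree on all products $F_1\alpha_{t_2}(F_2)\cdots\alpha_{t_k}(F_k)$. By (P1) and local normality they are equal.
\end{proof}

\section{Concluding Remarks}

We have shown that every state of a weakly coupled $\Pol(\varphi)_2$ model is a scattering state of its stable particles. One consequence is that the mass operator has no singular continuous spectrum, since this is true on Fock space. The theorem does not list the stable particles. In particular it does not decide whether the $\varphi^4_2$ model has eigenvalues embedded high in the continuum.

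Beyond (P1)--(P4), the smallness of the coupling was used only in Proposition~\ref{prop:W3}. It would be interesting to have the split property for wedges throughout the massive single-phase region. In a two-phase region (W4) should fail, and solitons would have to be included among the particles. In higher dimensions wedge inclusions are not split, and both the cuts and the function \eqref{eq:q} rely on the ordering of the line. We make no claim about these cases.

\appendix
\section{Proof of the Symbol Calculus}\label{app}

We prove Proposition~\ref{prop:calc}. Let $r$ be the exponent of Proposition~\ref{prop:empty} for the energy $E_1+3$, and put $a=1/(100r)$. By Fourier inversion in the arguments of $F$, it is enough to study
\[
 W(\chi)=\Gamma^*\e^{\ii\xi(\chi)}\Gamma=\frac1D\int_0^DW_y(\chi)\dd y,\qquad W_y(\chi)=Y_{B_y}^*\e^{\ii\xi(\chi)}Y_{B_y},
\]
for one function $\chi$ of order $R$, on vectors of energy at most $E_1+2$. We may assume that $R$ is at most a small power of $\lambda$, since otherwise the estimates are trivial. If $\|\Psi-V\Omega\|\le\eps$ with $V\in\Al(X)$, we replace $\Psi$ by $h_2(H)V\Omega$, where $h_2=1$ on $[0,E_1]$ and $h_2$ is supported below $E_1+1$. This accounts for the errors $C\eps$. The new vector is localized in $X^\ell$ up to $O(\lambda^{-\infty})$.

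\medskip\noindent
{\bf Good offsets.} By Proposition~\ref{prop:empty}, the mean over $y$ of $\sum_{b\in B_y}d_\Psi([b-3\ell,b+3\ell])^{1/2}$ is $O(\lambda^{2a-1/(8r)})=O(\lambda^{-10a})$. Call $y$ good if this sum is at most $\lambda^{-6a}$, and if $B_y$ keeps a distance $20\ell$ from the endpoints of $X$ and from $B$, when these are given. The other offsets form a fraction $O(\lambda^{-4a})$ and can be ignored. For good $y$, Lemma~\ref{lem:loc} gives a contraction $V$ with
\begin{equation}\label{eq:good}
 \|\Psi-V\Omega\|=O(\lambda^{-3a}),\qquad V\in\Al(X^{3\ell}\cap(B_y^{2\ell})^c),
\end{equation}
where $X=\R$ if no localization is assumed. By \eqref{eq:interf}, the vector $V\Omega^\otimes$ has energy at most $E_1+3$, up to $O(\lambda^{-3a})$.

\medskip\noindent
{\bf Ad (i).} Let $B'_{y'}$ be a second grid, possibly translated or built with $\lambda'$. Outside a fraction $O(\lambda^{-4a})$ of the pairs $(y,y')$, both offsets are good and the grids have distance at least $20\ell$. Then \eqref{eq:good} holds for their union $B''$. Let $g$ be the blockwise translation implemented by $\e^{\ii\xi(\chi)}$ for the grid $B_y$. Using \eqref{eq:inter} for $B_y$ and for $B''$, we get
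\[
 W_y(\chi)\Psi\approx\alpha_g(V)\Omega\approx Y_{B''}^*U(g)V\Omega^\otimes .
\]
The same holds for the second grid, with a translation $g'$. On every block of $B''$ the two translations differ by $O(RD/\lambda)$. As the total energy is bounded, $W_y(\chi)\Psi\approx W'_{y'}(\chi)\Psi$.

Averaging shows that $W(\chi)\Psi$ does not depend on the grid. It also shows that $W_y(\chi)\Psi\approx W(\chi)\Psi$ in $L^2(\mathrm dy/D)$, that is,
\begin{equation}\label{eq:GW}
 \Gamma W(\chi)\Psi\approx\e^{\ii\xi(\chi)}\Gamma\Psi .
\end{equation}
Finally, \eqref{eq:interf} applied to $\alpha_g(V)$ gives $F(\PP)W(\chi)\Psi\approx\Gamma^*F(H(\xi),P(\xi))\e^{\ii\xi(\chi)}\Gamma\Psi$. For $\chi=0$ this is the last claim of (i). For regular $f$ it also shows that $\Gamma^*f\Gamma\Psi$ lies in $\Hi_{E_1}$ up to $\approx$, so the left projection in $[f]$ is immaterial.

\medskip\noindent
{\bf Ad (ii).} The operator in \eqref{eq:good} is trivial on the blocks which do not meet $X^{3\ell}$. This gives the first claim. For the second, use \eqref{eq:good} with $X=\R$. Choose a good $y$ for which the component of $Y_{B_y}\Psi$ with a point outside the given region has norm at most $2\eps$. Then apply $\omega_i$ to $V$ for all blocks with $x_i$ outside that region.

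\medskip\noindent
{\bf Ad (iii).} Take $V$ as in \eqref{eq:good} and $g$ as in (i). The unitary $W_y(\chi)$ implements $\alpha_g$ on $\Al((B_y^{2\ell})^c)$ and fixes $\Omega$ up to $O(\lambda^{-\infty})$. On the tensor product belonging to $B$ we therefore have
\[
 W_y(\chi)^\otimes Y_B\Psi\approx\alpha_g(V)\Omega^\otimes\approx Y_BW_y(\chi)\Psi .
\]
Relation \eqref{eq:GW} is an operator norm estimate on vectors of bounded energy, so it can be used in each factor. It allows us to replace $W_y$ by $W$ on both sides.

\medskip\noindent
{\bf Ad (iv).} On the $l$-th component of $X^{|t|+4D}$ write $\chi(x)=(c_l+\theta_lx,\,c_l')$. Here $|\theta_l|\le R/\lambda$, and $\theta_l=0$ on unbounded components. Define Poincar\'e transformations by $U(g_l)=\exp\ii(c_lH+c_l'P+\theta_lK)$. We claim that
\begin{equation}\label{eq:boost}
 W(\chi)\Psi'\approx Y_B^*U(g)Y_B\Psi'\qquad\text{for }\Psi'=U(t)^*\Psi ,
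\end{equation}
with $B$ as in (iii). Take $V$ as in \eqref{eq:good} for $\Psi'$ and $X^{|t|}$. The map $g_l$ displaces the points of its component by $O(R)$, so \eqref{eq:inter} holds for both $B$ and $B_y$. If block $i$ of $B_y$ meets the $l$-th component of $X^{|t|+3\ell}$, the group law gives
\[
 U(g_l)=\exp\ii\big(\chi^0(x_i)H+\chi^1(x_i)P+\theta_lK_{x_i}\big)=\e^{\ii(\tilde\chi_i^0H+\tilde\chi_i^1P)}\,\e^{\ii\theta_lK_{x_i}},
\]
with $|\tilde\chi_i-\chi(x_i)|\le CR^2/\lambda$. Let $w_i$ be the last factor, acting on block $i$, and put $w_i=1$ on all other blocks. With $\Phi=V\Omega^\otimes$, claim \eqref{eq:boost} reduces to $\bigotimes_iw_i\,\Phi\approx\Phi$.

Let $\Phi_i=(1-\omega_i)(V)\Omega^\otimes$. Up to a weight $O(\lambda^{-6a})$, at most $N$ of the $O(\lambda^{2a})$ factors of $\Phi$ are orthogonal to $\Omega$. The $w_i$ preserve the set of these factors. Hence
\begin{equation}\label{eq:sumw}
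 \Big\|\Big(\bigotimes_iw_i-1\Big)\Phi\Big\|^2\le N\sum_i\|(w_i-1)\Phi_i\|^2+O(\lambda^{-6a}),\qquad\sum_i\|\Phi_i\|^2\le C .
\end{equation}
Consider a bounded block, and translate so that $x_i=0$. By Lemma~\ref{lem:loc}(iii),(i), $\Phi_i$ equals $\sum_jV_j\Omega\otimes e_j$ up to $O(\lambda^{-\infty})$, where $V_j\in\Al([-2D,2D])$ and $\sum_j\|V_j\|^2\le C$. Tomita's theorem gives
\[
 \|\e^{-\pi K_{-2D}}V_j\Omega\|\le\|V_j\|,\qquad\|\e^{\pi K_{2D}}V_j\Omega\|\le\|V_j\| .
\]
Put $D'=\lambda^{1-a/2}$. It follows that the components of $\Phi_i$ with $K_{-2D}\le-D'/2$ or $K_{2D}\ge D'/2$ are $O(\lambda^{-\infty})$. For $|u|\le D'$, the unitaries $\e^{\ii uK/D'}$ and $\e^{\ii uK_{\pm2D}/D'}$ differ by a translation of size $O(|u|D/D')$. So for a fixed smooth step function $\phi$, the Fourier representation of $\phi'$ gives
\[
 \big\|\big(\phi(K/D')-\phi(K_{\pm2D}/D')\big)1_{E_1+3}\big\|\le CD/D' .
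\]
Thus the component of $\Phi_i$ with $|K|\ge D'$ has norm at most $C\lambda^{-a/2}\|\Phi_i\|+O(\lambda^{-3a})$. On the remaining component $|\theta_lK|\le R\lambda^{-a/2}$. Therefore
\[
 \|(w_i-1)\Phi_i\|\le CR\lambda^{-a/2}\|\Phi_i\|+O(\lambda^{-3a}).
\]
Inserting this in \eqref{eq:sumw} proves \eqref{eq:boost}.

The gaps are wide enough for \eqref{eq:inter} to apply to the time translations as well. So
\[
 U(t)W(\chi)U(t)^*\Psi\approx Y_B^*\,U(t)^\otimes U(g)U(-t)^\otimes\,Y_B\Psi .
\]
By (T3) the conjugation replaces $c_l'$ by $c_l'+t\theta_l$. Let $\tilde\chi$ equal $(c_l+\theta_lx,\,c_l'+t\theta_l)$ on the components of $X^{4D}$, and interpolate linearly across the gaps. It has order $CR^2$. By \eqref{eq:boost} for the time $0$ and the function $\tilde\chi$, the right side is $\approx W(\tilde\chi)\Psi$. For configurations in $X^{3D}$ we have $\xi(\tilde\chi)=\xi_t(\chi)$. Now \eqref{eq:GW} and (ii) finish the proof. \qed

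\end{document}
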